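\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\ot}{\otimes}
\newcommand{\pa}{\partial}
\newcommand{\mt}{\emptyset}
\newcommand{\mi}{\underline}
\newcommand{\cab}[1]{\langle #1\rangle}
\newcommand{\one}{1^{\otimes}}
\newcommand{\Frob}{\mathbf{Frob}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\LL}{\mathbb{LL}}
\newcommand{\ELL}{\mathbb{ELL}}
\newcommand{\DLL}{\mathbb{DLL}}
\newcommand{\ann}{\mathfrak{a}}
\DeclareMathOperator{\BS}{BS}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\LR}{LR}
\DeclareMathOperator{\RR}{RR}

\title{A presentation of the singular Hecke category}
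\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every Coxeter system we present the singular Hecke 2-category by generators and relations, and we prove that singular double leaves are a basis of it. The realization need not be faithful, balanced, or defined over a field. Besides the relations of a Frobenius cube, only the dihedral Jones--Wenzl relations are required, together with one relation in each type $B_n$, $n\ge3$, when $2$ is not invertible.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Subject and motivation}

Elias, Snyder and Williamson \cite{ESW} constructed a diagrammatic 2-category $\Frob$ with an evaluation functor $\FF$ to Williamson's singular Soergel bimodules \cite{Wil}. Elias, Ko, Libedinsky and Patimo \cite{EKLP} defined diagrams in $\Frob$ called singular double leaves. Their main theorem says that $\FF$ sends these to a basis of each morphism space, provided that the realization is balanced, reflection faithful, and defined over a field.

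That theorem leaves two things open. Its hypotheses exclude integral forms, and affine Weyl groups in positive characteristic. It also does not determine the kernel of $\FF$. Finding the missing relations, and proving that double leaves span modulo them, are the last two items of the programme in \cite[\S1.1]{EKLP}.

Presentations are known in dihedral type \cite{Eli}, in universal type \cite{ELi}, in affine type $A_2$ \cite{EliQ}, and, in the language of foams, in finite type $A$ (see \cite[Appendix A]{HRW}). Relations in affine type $A$ appear in \cite{ELo}, and Fell \cite{Fell} treats the one-sided singular category. Abe \cite{Abe2} has constructed an algebraic model over complete local rings that does not need reflection faithfulness. The recent account in \cite[Introduction]{ET} describes the general presentation as open, and expects that further relations will be needed.

\subsection{The results}

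We complete this programme. We work over a commutative domain $\Bbbk$, and we assume faithfulness and Demazure surjectivity only on finite parabolic subgroups. The precise statements are in \S\ref{ss.conclusion}.
\begin{enumerate}
\item Singular double leaves give a basis of the bimodule maps that respect Abe's decomposition after localization. For a faithful realization these are all the bimodule maps (Theorem \ref{thmA}).
\item The kernel of $\FF$ is generated by one Jones--Wenzl relation for each pair $s,t$ with $3\le m_{st}<\infty$, and one explicit \emph{square relation} for each parabolic subgroup of type $B_n$, $n\ge3$. Double leaves are a basis of the quotient (Theorem \ref{thmB}).
\item The square relations can be omitted if $2$ is invertible. For $W$ of type $B_n$ they cannot be omitted otherwise (Theorem \ref{thmC}).
\end{enumerate}
For example, in every simply laced type it suffices to add the relation of type $A_2$ to $\Frob$. The Zamolodchikov relations of \cite{EW} are not imposed in any type. They hold for bimodules, so they follow from the presentation. The same applies to the $H_3$ relation, recently made explicit in \cite{Nec,San}.

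\subsection{Why no further relations appear}

Let $M$ be finitary of rank at least three, and let $X$ be a reduced word for its longest element. There are two diagrams for the idempotent that projects $X$ to its top summand. One passes through a region labelled $M$, and the other is a combination of ordinary double leaves. Their difference is an idempotent, and we must show that its image $N$ is zero. We prove that the ideal of polynomials killing $N$ is stable under all Demazure operators of $M$ and contains certain products of roots. This forces the ideal to contain $1$, except in type $B_n$ at the prime $2$.

This argument takes place inside an induction on the width of a diagram, a strategy due to Elias and Williamson \cite{EW}. We cannot quote their theorem, since the Zamolodchikov relations are not available in advance. The use of localization, and the reduction of singular questions to regular ones, follow Abe \cite{Abe1,Abe2}. The triangularity arguments are those of Libedinsky \cite{Lib} and of \cite{EKLP}.

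\subsection{Outline}

Part 1 fixes the diagrammatic tools (\S\ref{s.cubes}) and treats localization and ordinary double leaves (\S\ref{s.loc}). Part 2 states the relations and the theorems (\S\ref{s.rel}) and then proves them (\S\ref{s.proofs}).

\part{Background material and localization}

\section{Frobenius cubes and their diagrams}\label{s.cubes}

\subsection{Assumptions and notation}\label{ss.assume}

We use the notation of \cite{EKLP} for double cosets, redundancy, singular expressions and Bott--Samelson bimodules. All relations will be homogeneous, and we suppress grading shifts. The symbol $\doteq$ means equality up to a unit of $\Bbbk$.

Let $V$ be a realization of $(W,S)$ over a commutative domain $\Bbbk$, and let $R=\Sym(V)$. We assume the following for each finitary $M\subset S$.
\begin{itemize}
\item The restriction of $V$ to $W_M$ becomes balanced after the $\alpha_s$, $s\in M$, are multiplied by suitable units and the $\alpha_s^\vee$ by their inverses.
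\item The group $W_M$ acts faithfully on $V$.
\item The image of $\pa_{w_M}$ contains $1$.
\end{itemize}
The first condition makes $\pa_w$, for $w\in W_M$, well defined up to a unit. It is automatic for realizations in the sense of \cite{Haz}, by \cite[\S2]{Haz}, because the Coxeter graph of $M$ is a forest.

Fix a reduced word for $w_I$ for each irreducible finitary $I$, and concatenate these when $I$ is reducible. This defines $\pa_I\colon R\to R^I$. Choose a homogeneous $P_I$ with $\pa_I(P_I)=1$. For $I\subset K$ define $\pa^I_K\colon R^I\to R^K$ by $\pa_K=\pa^I_K\pa_I$. These traces form a cube of Frobenius extensions to which \cite{ESW} applies. See \cite[\S4]{Dem2} for the balanced case; the conditions involve one finitary set at a time and are insensitive to rescaling.

Write $\Delta^I_K=\Delta_{(1)}\ot\Delta_{(2)}$ for the coproduct element and $\mu^I_K=\Delta_{(1)}\Delta_{(2)}$. Up to a unit, $\mu^I_K$ is the product of the positive roots of $K$ that are not roots of $I$. We have
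\begin{equation}\label{trace}
\pa^I_K(f)=\sum_{w\in W_K/W_I}w(f/\mu^I_K),\qquad
\pa_I(\pa_s(f)g)=\pa_I(f\pa_s(g))\quad(s\in I).
\end{equation}

The 2-category $\Frob$ and the functor $\FF$ are those of \cite[\S\S5.4--5.5]{EKLP}. Juxtaposition of 1-morphisms and $\ot$ of 2-morphisms denote horizontal composition. The upside-down flip of $\phi$ is written $\bar\phi$.

\subsection{Cables}

For $I\subset K$ put $\cab{I,K}=[[I\subset K]]$ and $\cab{K,I}=[[K\supset I]]$. By the easy Reidemeister relations, these are independent of the order of the strands up to canonical isomorphism. Thus $\Frob$ is generated by polynomials, by cabled cups and caps, and by the transitivity isomorphisms $\cab{I,J}\cab{J,K}\cong\cab{I,K}$ for monotone chains.

Iterating the one-colour relations gives their cabled versions. Elements of $R^K$ slide through $\cab{I,K}$. A counterclockwise circle around $f\in R^I$ equals $\pa^I_K(f)$. Finally,
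\begin{equation}\label{neck}
\id_{\cab{K,I}\cab{I,K}}=\Delta_{(1)}\circ\mathrm{cup}\circ\mathrm{cap}\circ\Delta_{(2)}.
\end{equation}
So $\cab{K,I}\cab{I,K}$ is a direct sum of copies of the identity of $K$. A rotation of \eqref{neck} says that, on $\cab{I,K}\cab{K,I}$, the cap followed by the cup is multiplication by $\Delta^I_K$.

Put $B_K=\cab{\mt,K}\cab{K,\mt}$. Cups and caps make it a Frobenius algebra, with unit $\eta_K$, counit $\varepsilon_K$, product $m_K$ and coproduct $\delta_K$. For $I\subset K$ the clockwise cup gives an algebra map $j_{I,K}\colon B_I\to B_K$. These maps are transitive, and $\bar j_{I,K}$ is also the $180^\circ$ rotation of $j_{I,K}$.

Let $s\ne t$ lie in a finitary set $M$, and put $J=M\setminus s$, $K=M\setminus t$, $L=J\cap K$. In $\bar j_{K,M}\,j_{J,M}$ an $s$-cup and a $t$-cap overlap in a bigon labelled $M$. The first hard Reidemeister II relation pulls them apart:
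\begin{equation}\label{bigon}
\bar j_{K,M}\circ j_{J,M}=j_{L,K}\circ\nu_{st}\circ\bar j_{L,J},\qquad \nu_{st}:=\mu^J_M/\mu^L_K\in R^L.
\end{equation}
Up to a unit, $\nu_{st}$ is the product of the positive roots of $M$ whose support contains both $s$ and $t$.

\subsection{Words}

A \emph{word} $X=s_1\cdots s_n$, of length $|X|=n$, also denotes the 1-morphism $B_{s_1}\cdots B_{s_n}$. An element of $\BS(X)$ acts on $X$ by placing polynomials in its regions. If the letters of $X$ lie in a finitary set $M$, define
\[ \pi_X=\pi^M_X\colon X\to B_M \]
as $j_{s_1,M}\ot\dots\ot j_{s_n,M}$ followed by the iterated product, and put $\iota_X=\bar\pi_X$. Then $\FF(\iota_X)$ preserves the one-tensor $\one$. We identify $R\ot_{R^M}R$ with $\End_{R^M}(R)$ by $a\ot b\mapsto a\,\pa_M\, b$.

\begin{lem}\label{piiota}
For $y=f_0\ot\dots\ot f_n\in\BS(X)$, the composite $\pi_X\, y\,\iota_X$ is multiplication by the element of $R\ot_{R^M}R$ corresponding to $f_0\pa_{s_1}f_1\cdots\pa_{s_n}f_n$.
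\end{lem}

\begin{proof}
The morphism $j_{I,M}\bar j_{I,M}$ is multiplication by $\Delta^I_M$, which corresponds to $\pa_I$. This settles $n\le1$. By the circle relation, $m_M\circ((a\ot b)\ot(a'\ot b'))\circ\delta_M$ is multiplication by $a\pa_M(ba')\ot b'$. This corresponds to the composition of operators, and the general case follows.
\end{proof}

If $X$ is a reduced word for $w_M$, then $\pi_X\iota_X$ is therefore a unit $c_X\in\Bbbk$, equal to $1$ in the balanced case. Put $p_X=c_X^{-1}\pi_X$, so that $p_X\iota_X=\id$. For $M=\{s,t\}$, with reduced words $X\ne X'$ for $w_M$, the \emph{braid vertex} is $\beta=\iota_{X'}p_X\colon X\to X'$.

A \emph{layer} is a morphism $\id\ot g\ot\id$ between words, where $g$ is a polynomial, a braid vertex, or one of $\eta_s,\varepsilon_s,m_s,\delta_s$. A \emph{rex move} is a composite of braid layers. Its flip is a unit multiple of the reverse rex move. Since $\pi^M_X=j_{K,M}\pi^K_X$ for words $X$ in $K\subset M$, any rex move $\rho\colon X\to X'$ between words in $M$ satisfies
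\begin{equation}\label{absorb}
\rho\,\iota_X=\iota_{X'},\qquad \pi_{X'}\rho\doteq\pi_X .
\end{equation}
If $X$ is a reduced word for $w_M$, it follows that $p_{X'}\rho=p_X$. Likewise, $\pi_{X'}g=\pi_X$ for a layer $g\colon X\to X'$ of type $\eta_s$ or $m_s$.

We will also use the one-colour identities
\begin{equation}\label{force}
m_s(\id_s\ot f\ot\id_s)\delta_s=\id_s\ot\pa_s(f),\qquad
\id_s\ot f=s(f)\ot\id_s+\pa_s(f)\,\eta_s\varepsilon_s .
\end{equation}

\begin{lem}\label{wall}
Let $X$ and $X'$ be words in $M$.
\begin{enumerate}
\item Let $\phi\colon X\to X'$ be $\iota_{X'}\pi_X$, or a composite of layers with colours in $M$. Then $\phi\circ y\circ\iota_X=\FF(\phi)(y)\circ\iota_{X'}$ for all $y\in\BS(X)$.
\item There are $y_i,y_i'\in\BS(X)$ such that
\[\id_{XB_M}=\sum_i(y_i\iota_X\ot\id)\circ\delta_M\circ m_M\circ(\pi_Xy_i'\ot\id).\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) It suffices to find some $y'$ with $\phi y\iota_X=y'\iota_{X'}$, since evaluation at $1\ot1$ then identifies $y'$. The morphism $\iota_{AZA'}$ is a double coproduct followed by $\iota_A\ot\iota_Z\ot\iota_{A'}$. So for a layer we may assume that $\phi$ is a generator and that $M$ is its set of colours. The claim is clear for polynomials, $\varepsilon_s$ and $\delta_s$. For $\eta_s$ it holds because $\eta_s\varepsilon_s$ is multiplication by $\Delta^\mt_s$, and for $m_s$ it follows from \eqref{force}. For $\beta$ and for $\iota_{X'}\pi_X$ it follows from Lemma \ref{piiota}.

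(2) For $X=s$ this is \eqref{neck} for $\mt\subset\{s\}$, applied between $B_s$ and $B_M$. In general, apply that case to the letters of $X$ from right to left.
\end{proof}

\section{Localization}\label{s.loc}

\subsection{Admissible maps}

Let $Q$ be the fraction field of $R$, and let $Y=[I_0,\dots,I_d]$ be an $(I,J)$-expression. A \emph{stroll} on $Y$ is a sequence of cosets $x_kW_{I_k}$, starting with $W_I$, in which consecutive cosets are nested. It defines a ring map $\BS(Y)\to R$ by $f_0\ot\dots\ot f_d\mapsto\prod x_k(f_k)$. By Galois theory, applied at each step, these maps identify $Q\ot_{R^I}\BS(Y)$ with a product of copies of $Q$ indexed by strolls. Grouping the strolls by their last coset gives
\[ Q\ot_{R^I}\BS(Y)=\bigoplus_{c\in W/W_J}\BS(Y)^c .\]

\begin{defn}
A bimodule map $\phi\colon\BS(Y)\to\BS(Y')$ is \emph{admissible} if it preserves these decompositions. Its components are denoted $\phi^c$.
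\end{defn}

This is the condition used in \cite{Abe1,Abe2}. The action of $W_I$ on $Q$ permutes the components, so the \emph{support} $\{c:\phi^c\ne0\}$ may be regarded as a set of $(I,J)$-cosets.

The ring $R^J$ acts on $\BS(Y)^{xW_J}$ through $x$. If $V$ is faithful, distinct cosets give distinct embeddings $R^J\to Q$, so every bimodule map is admissible. In particular the generators of $\Frob$, each of which lives in a finite parabolic subgroup, evaluate to admissible maps. The component $xW_J$ of $Y$ and the component $c'$ of $Y'$ contribute to the component $xc'$ of $YY'$. Hence admissible maps are closed under $\ot$, and everything in the image of $\FF$ is admissible.

\subsection{The intersection form}

Define $\tr\colon\BS(Y)\to R^I$ by
\[\tr(f_0\ot\dots\ot f_d)=f_0\pa_1(f_1\pa_2(\cdots\pa_d(f_d)\cdots)),\]
where $\pa_k\colon R^{I_k}\to R^{I_{k-1}}$ is the trace or the inclusion. Put $(x,x')=\tr(xx')$; compare \cite{ET}. By \eqref{trace}, this form is diagonal and nondegenerate in the basis of strolls.

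The map $\FF(\bar\phi)$ is adjoint to $\FF(\phi)$. This is immediate for polynomials, transitivity isomorphisms, and counterclockwise cups and caps. For clockwise cups and caps it is the identity $\Delta_{(1)}\pa^I_K(\Delta_{(2)}f)=f$. It passes to horizontal composites because $(x\ot y,x'\ot y')=(x,x'\cdot(y,y'))$. In particular the components of $\FF(\bar\phi)$ are the adjoints of those of $\FF(\phi)$.

\subsection{Ordinary double leaves}

We recall the light leaves $\LL_e$ of \cite{Lib,EW}, indexed by subexpressions $e$ of a word $X$. Suppose that $X=X_0s$, and that a leaf from $X_0$ to a reduced word for $x$ has been built. Follow it by a rex move, tensor with $\id_s$, apply a \emph{step}, and finish with another rex move. If $xs>x$, the step is $\id\ot\varepsilon_s$ (type U0) or the identity (U1). If $xs<x$, the first rex move must reach a word ending in $s$, and the step is $\id\ot m_s$ (D0) or $\id\ot\varepsilon_sm_s$ (D1). Otherwise the rex moves are arbitrary.

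Given words $X$ and $Y$, choose a reduced word $X_w$ for each $w$. Choose leaves with target $X_w$ for the subexpressions of $X$ with endpoint $w$, and independently for those of $Y$. The composites $\overline{\LL}_f\LL_e$ form a \emph{system of double leaves}. The following is essentially in \cite{Abe1}; we include a proof under our hypotheses.

\begin{prop}\label{regular}
Every system of double leaves evaluates to a left $R$-basis of the admissible maps $\BS(X)\to\BS(Y)$. A map supported in a Bruhat ideal $\Sigma\subset W$ is a combination of double leaves with endpoints in $\Sigma$.
\end{prop}

\begin{proof}
We omit $\FF$ from the notation. Let $b_e\in\BS(X)$ have $P_{s_k}$ just to the left of the $k$-th strand whenever the $k$-th step of $e$ is a D, and $1$ elsewhere. Then $\LL_e(b_e)=\one$. Distinct subexpressions $e,e'$ with endpoint $w$ have distinct sequences of U's and D's, as one sees by reading backwards from $w$. If $e$ has a D at the first difference, then $\LL_e(b_{e'})=0$. So the matrix $(\LL_e^w(b_{e'}))$ is unitriangular over $R$. Consequently the $\LL^w_e$ form a basis of the dual of $\BS(X)^w$. By adjointness the $\overline{\LL}{}^w_f$ give a basis of $\BS(Y)^w$.

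A double leaf with endpoint $w$ is supported on $\{\le w\}$. Looking at a maximal endpoint in a linear relation now proves independence.

Next, the elements $n_f=\overline{\LL}_f(\one)$ form a left $R$-basis of $\BS(Y)$. Indeed, $\BS(Y_0s)=\BS(Y_0)\ot_{R^s}R$ has the submodule $\BS(Y_0)\ot1$, and $n\ot g\mapsto n\,\pa_s(g)$ identifies the quotient with $\BS(Y_0)$. A subexpression $f$ of $Y_0$ has two extensions. Up to units, the one of type U1 or D0 gives $n_f\ot1$, and the other gives an element that maps to $n_f$ in the quotient. The claim follows by induction.

Let $\phi$ be admissible and supported in $\Sigma$, which we may take finite. Let $w$ be maximal in $\Sigma$, and write $\phi^w=\sum r_{ef}\overline{\LL}{}^w_f\LL_e^w$ with $r_{ef}\in Q$. In the expansion of $\phi(b_{e'})$ in the basis $\{n_f\}$, only endpoints in $\Sigma$ occur: otherwise look at the component of a maximal endpoint outside $\Sigma$. Taking the $w$-component gives $\sum_er_{ef}\LL^w_e(b_{e'})\in R$. By unitriangularity, $r_{ef}\in R$. Subtract $\sum r_{ef}\overline{\LL}_f\LL_e$ and use induction on $|\Sigma|$.
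\end{proof}

Let $Z$ be a word in $M$ that contains a reduced word for $w_M$ as a subword. The leaf $\kappa$ of $Z$ whose steps are all U1 or D0 ends at a reduced word $X$ for $w_M$. It consists of rex moves and products, so
\begin{equation}\label{demprod}
\pi_Z\doteq p_X\circ\kappa .
\end{equation}

\part{The presentation}

\section{The relations}\label{s.rel}

\subsection{The dihedral relation}

Call a morphism between words \emph{braid-free} if it is a linear combination of composites of layers other than braid layers. Let $m=m_{st}<\infty$, and let $X$ be a reduced word for $w_{\{s,t\}}$.

\begin{lem}\label{JWexists}
In $\Frob$ there is a unique braid-free $JW_X\in\End(X)$ such that $\FF(JW_X)=\FF(\iota_Xp_X)$.
\end{lem}

This is the morphism attached in \cite{Eli} to the two-coloured Jones--Wenzl projector on $m-1$ strands. We use only the characterization in the lemma, which is proved in \S\ref{ss.width}. Elias's relation is
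\begin{equation}\label{JW}\tag{JW}
\iota_Xp_X=JW_X .
\end{equation}
We impose it for one of the two choices of $X$. For $m=3$ and $V$ balanced, $JW_{sts}=\id+\bar\psi\psi$, where $\psi=m_s(\id_s\ot\varepsilon_t\ot\id_s)$.

\subsection{The square relation}\label{ss.square}

Let $M=\{s_1,\dots,s_n\}$ have type $B_n$ with $n\ge3$, where the bond labelled $4$ joins $s_{n-1}$ and $s_n$. Put $s=s_1$ and $t=s_2$, and let $J,K,L$ and $\nu=\nu_{st}$ be as in \eqref{bigon}. Then $\pa^L_K=\pa_s$ and $\mu^J_M=\alpha_s\nu$.

In the usual labelling of the roots, $\nu$ is the product of $e_1$, $e_1+e_2$ and the $e_1\pm e_k$ with $k\ge3$. Similarly $\mu^L_J$ is the product of $e_2$ and the $e_2\pm e_k$ with $k\ge3$. Hence
\[ \theta:=s(\nu)/\mu^L_J\in R^K \]
is a unit multiple of the root labelled $e_1+e_2$. For $h\in R^L$ put
\[ T(h)=\frac{\pa^L_J(\nu h)-\theta h}{\alpha_s}. \]

Let $Y=[J,L,K,L,J]$. Let $\varphi\colon[J,M,J]\to Y$ be a counterclockwise $t$-cup followed by two right-facing crossings. The only region labelled $M$ in $\varphi\bar\varphi$ is a square. Let $\lambda\colon Y\to[J,L,J]$ be the clockwise $s$-cap. With $\Delta^L_J=\Delta_{(1)}\ot\Delta_{(2)}$, the \emph{square relation} is
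\begin{equation}\label{Sq}\tag{Sq}
\varphi\bar\varphi=\theta\cdot\id_Y+\bar\lambda\circ\bigl(T(\Delta_{(1)})\circ\mathrm{cup}\circ\mathrm{cap}\circ\Delta_{(2)}\bigr)\circ\lambda .
\end{equation}
Here $\theta$ sits in the region $K$. The term in parentheses is an endomorphism of $[J,L,J]$ that evaluates to $T$.

\begin{lem}\label{squareholds}
The operator $T$ preserves $R^L$. The relation \eqref{Sq} holds after evaluation and is invariant under the flip.
\end{lem}

\subsection{Conclusion}\label{ss.conclusion}

Let $Y$ and $Y'$ be $(I,J)$-expressions. Recall from \cite[\S7]{EKLP} that a coterminal sprinkled triple $U=(p,e,f)$ consists of an $(I,J)$-coset $p$ and sprinkled paths $e,f$, subordinate to $Y,Y'$, with terminus $p$. For $g\in R_p=R^{\LR(p)}$ one has the singular double leaf
\[ \DLL(U,g)=\overline{\LL}_f\circ g\circ\LL_e .\]
It factors through a reduced expression $Y_p=\cab{I,\LR(p)}\,Y_p^{\mathrm{core}}\,\cab{\RR(p),J}$ for $p$; we absorb the rex moves to $Y_p$ into the leaves. All choices in the construction are arbitrary. The following theorems hold under the assumptions of \S\ref{ss.assume}.

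\begin{thm}\label{thmA}
The map $(g_U)\mapsto\sum_U\FF(\DLL(U,g_U))$ is a bijection from $\bigoplus_{U=(p,e,f)}R_p$ to the space of admissible maps $\BS(Y)\to\BS(Y')$. If $V$ is faithful, this is the space of all bimodule maps.
\end{thm}

\begin{thm}\label{thmB}
Let $\DD$ be the quotient of $\Frob$ by \eqref{JW}, for all pairs with $3\le m_{st}<\infty$, and by \eqref{Sq}, for all subsets of type $B_n$ with $n\ge3$. Then $\FF$ is injective on the 2-morphisms of $\DD$. Consequently every 2-morphism $Y\to Y'$ of $\DD$ has a unique expression $\sum_U\DLL(U,g_U)$.
\end{thm}

\begin{thm}\label{thmC}
If $2$ is invertible in $\Bbbk$, then the relations \eqref{Sq} follow from the relations \eqref{JW}. If $W$ has type $B_n$ with $n\ge3$ and $2$ is not invertible, then they do not.
\end{thm}

\section{Proofs}\label{s.proofs}

\subsection{Singular double leaves}

We omit $\FF$ from the notation in this subsection. We first redo, in our setting, the two evaluations in \cite[\S6.4 and \S8.8]{EKLP}.

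\begin{lem}\label{triang}
Singular rex moves preserve $\one$ up to a unit. Fix $Y$ and $p$. There are elements $b_e\in\BS(Y)$, and a total order on the sprinkled paths $e$ with terminus $p$, such that $\LL_e(b_e)\doteq\one$ and $\LL_e(b_{e'})=0$ for $e\prec e'$.
\end{lem}

\begin{proof}
Up-, down- and right-facing crossings, counterclockwise cups and clockwise caps all preserve $\one$. This covers the descending steps of a leaf, and every elementary rex move except the switchback move $\psi\colon Z\to\cab{I,M}\cab{M,J}$. The flip $\bar\psi$ is covered, and $\psi$ has degree zero, so $\psi(\one)=u\one$ with $u\in\Bbbk$. By adjointness, $u\,\pa^J_M(g)=\tr(\one_Z\cdot g)$ for all $g\in R^J$. The right side is the Demazure operator of $Z$ applied to $g$. The two expressions are reduced for the same coset, so $u$ is a unit by \cite[Proposition 3.17]{Dem2}.

Now take an ascending step, with Grassmannian pair $m\subset n$ for $(I',J,s)$ and sprinkle $\pa_{\LR(m)}\pa_y(P_{I'})$. The flip of $\ELL([m,n])$ preserves $\one$, and the target of $\ELL([m,n])$ is $R^{I'}$. By adjointness, $\ELL([m,n])=\tr$. Using \eqref{trace}, the sprinkled step therefore sends $\one\ot\pa_J\pa_x(P_{Js})$, for $x\in W_{Js}$, to a unit multiple of
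\[ \pa_{I'}\bigl(\pa_y(P_{I'})\,\pa_{\mi m}\pa_J\pa_x(P_{Js})\bigr)\doteq\pa_{I'}\bigl(P_{I'}\,\pa_{y^{-1}}\pa_{\mi m}\pa_J\pa_x(P_{Js})\bigr).\]
The product $y^{-1}\mi m\,w_J$ is reduced. So this value is a unit for $x=y^\circ:=w_J\mi m^{-1}yw_{Js}$, and it is zero for every other $x$ with $\ell(x)\ge\ell(y^\circ)$.

Let $b_e$ have the factor $\pa_J\pa_{y^\circ}(P_{Js})$ at each ascending step, and $1$ elsewhere. Distinct coterminal sprinkled paths have distinct sequences $(y^\circ)$; this is the purely combinatorial lemma of \cite[\S8.7]{EKLP}. Order these sequences lexicographically, using a total order on $W$ that refines length. Evaluating one step at a time gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Fix $p$ and put $c=\mi pW_J$. The number of strolls on $Y$ ending at $c$ equals the number of sprinkled paths with terminus $p$, because both obey the same recursion. Indeed, for a coset pair $p\subset q$, the coset $\mi qW_{Js}$ contains $[W_{\LR(q)}:W_{\LR(p)}]$ cosets $xW_J$ lying in $p$, and this is the number of sprinkles.

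In particular $\BS(Y_p)^c=Q$. The image of $\BS(Y_p)$ in it is fixed by the stabilizer $W_{\LR(p)}$ of $c$ in $W_I$, so it lies in $R_p$. The endomorphism $g\in R_p$ of $Y_p$ acts on this component as the scalar $g$. By Lemma \ref{triang}, the matrix $(\LL_e^c(b_{e'}))$ is invertible over $R_p$. Hence the $\LL^c_e$ form a basis of the dual of $\BS(Y)^c$, and
\begin{equation}\label{stalk}
H^c\in\sum_eR_p\,\LL_e^c\qquad\text{for every admissible }H\colon\BS(Y)\to\BS(Y_p).
\end{equation}
The adjoint statements hold for flipped leaves. A map factoring through $Y_p$ is supported on $\{\le p\}$, so injectivity follows by looking at a maximal $p$.

Let $\phi$ be admissible and supported in a finite Bruhat ideal $\Sigma$ of $(I,J)$-cosets, and let $p$ be maximal in $\Sigma$. By \eqref{stalk}, its adjoint, and induction on $|\Sigma|$, it is enough to show that $\phi^c$ is the $c$-component of a sum of diagrams factoring through $Y_p$.

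By \eqref{neck}, any $(\mt,\mt)$-expression is a retract of a product of $B_K$'s. Since $p_X\iota_X=\id$, it is then a retract of a word. Apply Proposition \ref{regular} to $\cab{\mt,I}\,\phi\,\cab{J,\mt}$, and use \eqref{neck} again at both ends. This writes $\phi$ as a sum of diagrams factoring through objects $\cab{I,\mt}X_w\cab{\mt,J}$ with $W_IwW_J\in\Sigma$. Only the terms with $w\in p$ contribute to $\phi^c$. For these, choose $X_w=X_uX_{\mi p}X_v$ with $u\in W_I$ and $v\in W_J$. The object is then a direct sum of copies of $Z=\cab{I,\mt}X_{\mi p}\cab{\mt,J}$.

Put $K=\LR(p)$ and $L=\RR(p)$. Both $\cab{K,\mt}X_{\mi p}$ and $Y_p^{\mathrm{core}}\cab{L,\mt}$ are reduced expressions for the $(K,\mt)$-coset $W_K\mi p$. By the singular Matsumoto theorem \cite[Theorem 5.30]{EKo}, there is a rex move from the first to the second and back. By Lemma \ref{triang}, a unit multiple of this composite differs from the identity by a map supported on cosets $W_Ky$ with $y<\mi p$. No such $y$ lies in $p$. After tensoring with $\cab{I,K}$ and $\cab{\mt,J}$, we find that $\id_Z$ agrees at $c$ with a diagram factoring through $\cab{I,K}Y_p^{\mathrm{core}}\cab{L,\mt}\cab{\mt,J}$. This object is a direct sum of copies of $Y_p$.
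\end{proof}

\subsection{Evaluation of the square}

\begin{proof}[Proof of Lemma \ref{squareholds}]
We have $\BS(Y)=R^L\ot_{R^K}R^L$. For a tensor $x=\sum f\ot f'$, write $x_w=\sum f\,w(f')$. Let $x\in\BS(Y)$ and $b=\FF(\bar\varphi)(x)\in R^J\ot_{R^M}R^J$. Since $\FF(\varphi)$ preserves $\one$, adjointness and \eqref{trace} give, for all $g\in R^J$,
\[ \sum_{w\in W_M/W_J}\frac{b_w\,w(g)}{w(\mu^J_M)}=\tr(xg)=\sum_{u\in W_J/W_L}u\left(\frac{x_1\,g-x_s\,s(g)}{\alpha_s\,\mu^L_J}\right).\]
The cosets $usW_J$ are pairwise distinct and different from $W_J$. Comparing the coefficients of $g$ and of $s(g)$ gives
\[ b_1=\pa^L_J(\nu x_1),\qquad b_s=\theta x_s .\]

Choose $d\in R^L$ of degree two with $\pa_s(d)=1$. Then $1\ot1$ and $\Delta^L_K=d\ot1-1\ot s(d)$ form a left $R^L$-basis of $\BS(Y)$. We have $(\Delta^L_K)_1=\alpha_s$ and $(\Delta^L_K)_s=0$. The $s$-component of $\FF(\varphi\bar\varphi)(x)-\theta x$ vanishes, so this element equals $h\Delta^L_K$ for some $h\in R^L$. Its $1$-component shows that $h=T(x_1)$. Since $\FF(\lambda)(x)=x_1$ and $\FF(\bar\lambda)(h)=h\Delta^L_K$, the first two claims follow.

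Finally, $\FF(\varphi\bar\varphi)-\theta$ is self-adjoint, $\FF(\lambda)$ is surjective, and $\FF(\bar\lambda)$ is injective. So $T$ is self-adjoint, which means that the tensor $T(\Delta_{(1)})\ot\Delta_{(2)}$ is symmetric.
\end{proof}

\subsection{Invertible primes}

Let $M$ be finitary, and rescale so that $V$ is balanced on $W_M$. Let $\mathbb F$ be the quotient of $\Bbbk$ by a maximal ideal, and suppose that it has characteristic $l>0$. The Cartan matrix makes $\Lambda=\mathbb F^M$ a representation of $W_M$, whose coroots are the coordinate functions. The map $v\mapsto(\alpha_s^\vee(v))_{s\in M}$ induces an equivariant map $R\to\Sym(\Lambda)$. It commutes with Demazure operators, which are defined on $\Sym(\Lambda)$ by the twisted Leibniz rule.

\begin{lem}\label{primes}
If $g\in W_M$ has order $l$, then $(1-g)\Lambda$ contains the image of a root. Moreover, the following integer is invertible in $\Bbbk$: $2$ if $M$ has type $D_n$ ($n\ge4$) or $H_3$; $6$ in types $F_4$, $E_6$, $E_7$; and $30$ in types $E_8$, $H_4$.
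\end{lem}

\begin{proof}
By \eqref{trace}, $\mu^\mt_M=\sum_w(-1)^{\ell(w)}w(P_M)$. The element $g$ acts trivially modulo the prime ideal generated by $(1-g)\Lambda$. Grouping the sum by cosets $\langle g\rangle w$ shows that the image of $\mu^\mt_M$ lies in this ideal. Hence so does one of its linear factors.

Each of the listed types contains $D_4$, $F_4$ or $H_3$. In these three types $w_M=-1$ on $\Lambda$. No root vanishes in $\Lambda$, because each simple root pairs to a unit with some coroot. So $l\ne2$.

Let $l$ be odd. In types $E$ and $F$, a further rescaling makes $\Lambda$ a base change of the weight lattice. On the symmetric algebra of that lattice, the integers in the image of $\pa_M$ are the multiples of the torsion index \cite{Dem}. This index is divisible by $3$ in types $F_4,E_6,E_7,E_8$, and by $5$ in type $E_8$. This excludes these values of $l$.

In type $H_4$ the Cartan matrix is unimodular over $\mathbb Z[\frac{1+\sqrt5}2]$. So $\Lambda$ is a base change of the root lattice, and it has an invariant form with $(\alpha,\alpha)=2$ for all roots. For $l=3$ or $5$, let $g$ be left multiplication by an element of order $l$ in the binary icosahedral group. Then $g+g^{-1}$ is a scalar $a$, with $a=-1$ or $a^2+a=1$ respectively. In both cases $a=2$ in $\mathbb F$. Therefore $((1-g)x,(1-g)x)=(2-a)(x,x)=0$, and $(1-g)\Lambda$ contains no root. This contradicts the first claim.
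\end{proof}

\subsection{Width}\label{ss.width}

Through \S\ref{ss.reduce} we work in $\DD$, except that \emph{we do not impose \eqref{Sq} if $2$ is invertible}. In this way we prove Theorem \ref{thmB} and the first half of Theorem \ref{thmC} together.

Let $\EE(X,Y)$ be the span of the composites of layers from $X$ to $Y$. Let $\EE_n(X,Y)$ be the span of those composites in which every word, including $X$ and $Y$, has length at most $n$. Let $\II_n\subset\EE_n$ be the span of those that also pass through a word of length less than $n$.

Call an $R$-submodule of $\EE(X,Y)$ \emph{standard} if it contains all double leaves and $\FF$ is injective on it. By Proposition \ref{regular}, a submodule containing all double leaves is standard exactly when some system spans it, and then every system does.

\begin{prop}\label{main}
The following hold for all $n\ge0$.
\begin{itemize}
\item[$(\mathrm A_n)$] $\EE_n(X,Y)$ is standard whenever $|X|,|Y|\le n$.
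\item[$(\mathrm B_n)$] If $\ell(w_M)=n$ and $X$ is a reduced word for $w_M$, then $\iota_Xp_X\in\id_X+\II_n$.
\end{itemize}
\end{prop}

The proof is an induction on $n$, in five stages. If all $m_{st}$ are infinite, there are no added relations and no braid vertices, and the proof uses neither Lemma \ref{JWexists} nor Lemmas \ref{polygon} and \ref{dihedral}. We may therefore assume the proposition for the universal Coxeter group on $S$, acting on $V$ through $W$. Its braid-free morphisms map onto those for $W$. Consequently:
\begin{equation}\label{free}
\parbox{0.85\textwidth}{Braid-free morphisms are spanned by the double leaves of the universal Coxeter group, and $\FF$ is injective on them.}
\end{equation}

\begin{proof}[Proof of Lemma \ref{JWexists}]
Expand $\FF(\iota_Xp_X)$ in a system of double leaves whose top member is $\id_X$. The other members involve only elements of length less than $m$, so they are braid-free. Uniqueness follows from \eqref{free}.
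\end{proof}

By uniqueness, \eqref{JW} is invariant under the flip. Hence the flip descends to $\DD$. We now prepare the induction. For $F\colon X_0s\to Y$ and $G\colon Y\to X_0s$, put
\[ F^\uparrow=(F\ot\id_s)(\id\ot\delta_s)\colon X_0s\to Ys,\qquad G^\downarrow=(\id\ot m_s)(G\ot\id_s)\colon Ys\to X_0s .\]

\begin{lem}\label{bend}
If $F$ and $G$ are double leaves, then $F^\uparrow$ and $G^\downarrow$ lie in $\EE_k$, where $k=\max(|X_0|,|Y|)+1$.
\end{lem}

\begin{proof}
Write $F=h\,\sigma\,(g\ot\id_s)$, where $\sigma$ is the last step, $g\in\EE_{|X_0|}$ and $h\in\EE_{|Y|}$. Then $F^\uparrow=(h\ot\id_s)\,\sigma^\uparrow\,(g\ot\id_s)$. For $\sigma$ of type U0, U1, D0, D1, the morphism $\sigma^\uparrow$ is respectively $\id$, $\id\ot\delta_s$, $\id\ot\delta_sm_s$, $\id\ot m_s$. Flipping gives the claim for $G$.
\end{proof}

\begin{lem}\label{factor}
Fix $X$, $Y$ and $k$. For $|Z|\le k$ let $\mathcal P(Z)\subset\EE(X,Z)$ and $\mathcal Q(Z)\subset\EE(Z,Y)$ be standard, and suppose that both families are stable under composition with $\EE_k$. Then, for any system of double leaves from $X$ to $Y$, each $\mathcal Q(Z)\circ\mathcal P(Z)$ lies in the span of the members whose endpoints have length at most $k$.
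\end{lem}

\begin{proof}
Use induction on $|Z|$. Expand the element of $\mathcal P(Z)$ using the given leaves of $X$. This reduces us to a composite $q\,\LL_e$ with $q\in\mathcal Q(X_w)$ and $\ell(w)\le|Z|$. Expand $q$ using the given leaves of $Y$, with the identity as the top leaf of $X_w$. The terms with endpoint $w$ give members of the system, and the others factor through shorter words.
\end{proof}

\begin{defn}
Let $|Y|<n$. If $|X|<n$, put $\Gamma_n(X,Y)=\EE_{n-1}(X,Y)$. If $X=X_0s$ has length $n$, let $\Gamma_n(X,Y)$ be the span of the morphisms
\[ \text{(a)}\ \ h\,(g\ot\id_s),\qquad \text{(b)}\ \ g\ot\varepsilon_s,\qquad \text{(c)}\ \ h\,(\id\ot m_s)(g\ot\id_s),\]
where $g$ and $h$ lie in $\EE_{n-1}$.
\end{defn}

These spaces lie in $\EE_n$ and contain all double leaves. They are stable under postcomposition with $\EE_{n-1}$. For sources of length $n$, they are also stable under precomposition with $\EE_{n-1}\ot\id_s$. Moreover $\id_A\ot\Gamma_n\subset\Gamma_{|A|+n}$.

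In the next two lemmas $M=\{s,t\}$ and $m=m_{st}<\infty$.

\begin{lem}\label{polygon}
Let $Y$ and $Z$ be words in $M$. Suppose that the cyclic word formed by $Z$ and the reverse of $Y$ changes colour at most $2m-2$ times. Then $\iota_Y\pi_Z$ is braid-free in $\DD$.
\end{lem}

\begin{proof}
Put $v_C=\varepsilon_M\pi_C$. This diagram is a disc labelled $M$ with one leg for each letter of $C$. By isotopy, rotating it rotates $C$, and bending $\iota_Y\pi_Z$ gives $v_{ZY^{\mathrm{rev}}}$. Composing $v_C$ with $\eta$ deletes a letter, and composing it with a product doubles a letter. All these operations preserve braid-free morphisms. So it suffices to treat one word $C$ with exactly $2m-2$ changes of colour. For $m\ge3$, the relation \eqref{JW} treats $C=XX^{\mathrm{rev}}$. For $m=2$, the relation \eqref{bigon} treats $C=st$.
\end{proof}

\begin{lem}\label{dihedral}
Let $\beta\colon X'\to X$ be a braid vertex. Let $A$ be a reduced word in $M$, and let $\chi\colon AX\to Z$ be a light leaf with $|Z|<n:=|A|+m$. Then $\chi(\id_A\ot\beta)\in\Gamma_n$.
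\end{lem}

\begin{proof}
Suppose that $A$ is empty. The first step of $\chi$ that is not U1 is U0, and no braid move is possible before it. So $\chi$ is a layer $\varepsilon\colon X\to Y$ followed by an element of $\EE_{m-1}$. The composite of that layer with $\beta$ is $\iota_Yp_{X'}$, which has $2m-1$ legs. It is braid-free by Lemma \ref{polygon}, and so lies in $\Gamma_m$ by \eqref{free}.

Now let $A$ be nonempty, so that $m<n$. By Lemma \ref{wall}(2),
\[\id_A\ot\beta\doteq\sum_i y_i\,\iota_{AX}\,\pi_{AX'}\,y_i',\qquad y_i,y_i'\in\BS(A).\]
By Lemma \ref{wall}(1) and \eqref{demprod}, we get $\chi(\id_A\ot\beta)=\sum_iy_i''\,\iota_Z\,p_{X'}\,\kappa\,y_i'$ for some $y_i''\in\BS(Z)$. Here $\kappa\,y_i'\in\Gamma_n$. The reduced word $Z$ is a subword of $X$ or of $X'$. Hence $\iota_Zp_{X'}$ is one or two braid vertices followed by counits, and it lies in $\EE_m\subset\EE_{n-1}$.
\end{proof}

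Proposition \ref{main} is clear for $n=0$. Fix $n\ge1$ and assume it for all smaller values. We will use the following consequences, obtained by expanding in a suitable system of double leaves. Let $g\in\EE_{n-1}(X,Y)$.
\begin{enumerate}
\item[(I1)] $g\in\EE_{\max(|X|,|Y|)}$.
\item[(I2)] If $X$ and $Y$ are reduced words of length $n-1$ for the same element, then $g$ is congruent modulo $\II_{n-1}$ to a polynomial multiple of any prescribed rex move. Otherwise $g\in\II_{n-1}$.
\item[(I3)] When defined, $g^\uparrow\in\EE_{n-1}$ if $|Y|\le n-2$, and $g^\downarrow\in\EE_{n-1}$ if $|X|\le n-2$. This uses Lemma \ref{bend}.
\end{enumerate}

\subsection{First stage: $\Gamma_n$ is standard}

Let $X=X_0s$ have length $n$.

Suppose that $|Y|\le n-2$. Adjunction sends $F\colon X\to Y$ to $F^\uparrow(\id\ot\eta_s)\colon X_0\to Ys$. It sends the morphisms (a), (b), (c) to
\[ h^\uparrow(\id\ot\eta_s)\,g,\qquad g\ot\eta_s,\qquad h^\uparrow g .\]
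These lie in $\EE_{n-1}$ by (I3). So $\FF$ is injective on $\Gamma_n(X,Y)$.

Suppose that $|Y|=n-1$, and put $\Gamma'=\sum_{|Z|\le n-2}\EE_{n-1}(Z,Y)\circ\Gamma_n(X,Z)$. By the previous case and Lemma \ref{factor}, $\Gamma'$ is spanned by the members of any system whose endpoints have length at most $n-2$. Apply (I2) to $h$ in (a) and (c), and to $g$ in (b). If $Y$ is not reduced, this gives $\Gamma_n(X,Y)=\Gamma'$. So let $Y$ be a reduced word for $w$. It remains to span $\Gamma_n(X,Y)/\Gamma'$ by one leaf for each subexpression with endpoint $w$.

If $ws>w$, the morphisms (a) and (c) vanish modulo $\Gamma'$. The morphisms (b) vanish too, unless $X_0$ is a reduced word for $w$. In that case they are multiples of a single leaf ending in U0.

If $ws<w$, fix a reduced word $Z$ for $ws$ and a rex move $\rho\colon Zs\to Y$. A rex move of the form $\rho'\ot\id_s$ can be absorbed into $g$. So we may assume that $h=\rho$ in (a) and (c), and that $g$ factors through $\rho$ in (b). By \eqref{neck}, $\id_s\ot\varepsilon_s$ is a sum of copies of $m_s$ decorated with polynomials above and between its legs. This reduces (b) to (c).

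In (c), apply (I2) to $g$. The rex move, if there is one, gives the leaf ending in D0. A term $g''g'$ passing through a word of length at most $n-2$ gives $\rho\,(g'')^\downarrow(g'\ot\id_s)$, which has type (a) by (I3). Finally, in (a) expand $g\colon X_0\to Z$ in double leaves. Those with endpoint $ws$ give the leaves ending in U1, and the others give elements of $\Gamma'$.

\subsection{Second stage: $\Gamma_n=\EE_n$}

Let $|Y|<n$. We show that $F\phi\in\Gamma_n(X',Y)$ for every $F\in\Gamma_n(X,Y)$ and every layer $\phi\colon X'\to X$ in $\EE_n$. We may assume that $X$ or $X'$ has length $n$.

\emph{Layers $\phi=\phi_0\ot\id_s$.} The claim is clear if $|X'|=n$. Otherwise $|X|=n$ and $|X'|=n-1$. Then $F\phi\in\EE_{n-1}$: use (I1) for type (a), the interchange law for type (b), and (I3) for type (c).

The remaining layers have their generator at the right end. By \eqref{force}, a polynomial in the last region reduces to the other cases.

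\emph{The generators $\varepsilon_s$ and $m_s$.} Here $F\in\EE_{n-1}$, and $F\phi$ has type (b) or (c).

\emph{The generator $\eta_s$.} For the three types, $F\phi$ equals $h(\id\ot\eta_s)g$, $g\ot\alpha_s$ and $hg$. All three lie in $\EE_{n-1}$.

\emph{The generator $\delta_s$.} For type (a) we get $hg^\uparrow$, which lies in $\EE_{n-1}$ by (I3). For type (b) we get $g$. For type (c), both the source and the target of $g$ end in $s$. Apply (I2) with a rex move of the form $\rho\ot\id_s$. This rex move contributes zero, because $m_s\delta_s=0$. A term $g''g'$ passing through a word of length at most $n-2$ contributes $h(g'')^\downarrow(g')^\uparrow$, which lies in $\EE_{n-1}$.

\emph{A braid vertex.} Let $\phi=\id_A\ot\beta\colon AX_1'\to AX_1$, with colours $s,t$. By the first stage we may take $F$ from a system of double leaves of our choice. Write $F=F_1(\LL\ot\id_{X_1})$, where $\LL$ is a leaf of $A$ with endpoint $x$. If $\ell(x)<|A|$, then $F_1(\id\ot\beta)\in\EE_{n-1}$, and $F\phi$ has type (a).

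Otherwise $A$ is reduced and $\LL$ is a rex move. Write $x=yu$, where $u\in W_{\{s,t\}}$ and $y$ is minimal in $yW_{\{s,t\}}$. Choose $\LL$ with target $X_yX_u$, and perform the remaining steps inside the dihedral group. Then
\[F=h\,(\id_{X_y}\ot\chi)(\LL\ot\id_{X_1}),\]
where $\chi$ is a leaf of $X_uX_1$ and $h\in\EE_{n-1}$. Lemma \ref{dihedral} gives $F\phi\in\Gamma_n$.

Since $\id_Y\in\Gamma_n(Y,Y)$, we conclude that $\EE_n(X,Y)=\Gamma_n(X,Y)$. Using also the flip, $(\mathrm A_n)$ holds unless $|X|=|Y|=n$.

\subsection{Third stage: words of length $n$}

Let $|X|=|Y|=n$. By the second stage and Lemma \ref{factor}, $\II_n(X,Y)$ is spanned by the members of any system whose endpoints have length less than $n$. In particular,
\begin{equation}\label{lowerinj}
\FF\text{ is injective on }\II_n(X,Y).
\end{equation}

The statement $(\mathrm B_n)$ is trivial for $|M|\le1$. For $|M|=2$, Lemma \ref{polygon} and \eqref{free} give $\iota_Xp_X\in r\id+\II_n$ for some $r\in R$. The map $\FF(\iota_Xp_X)$ preserves $\one$, and $\II_n$ vanishes on the component $w_M$. Hence $r=1$.

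The composite of the two braid vertices is $\iota_Xp_X$, so rex moves between words of length $n$ are invertible modulo $\II_n$. A nonreduced word is related by braid moves to a word containing $ss$, and $\id_{ss}\in\II_2$ by \eqref{neck}. So its identity lies in $\II_n$. A composite of layers that stays in length $n$ uses only polynomials and braid vertices. By \eqref{force}, the polynomials can be moved to the left modulo $\II_n$. Thus $(\mathrm A_n)$ is reduced to the following statement.
\begin{equation}\label{rexunique}
\parbox{0.85\textwidth}{Any two rex moves between the same reduced words of length $n$ agree modulo $\II_n$.}
\end{equation}

\subsection{Fourth stage: the top idempotent}

We prove $(\mathrm B_n)$ for $|M|\ge3$. Let $X$ be a reduced word for $w_M$. Expand $\FF(\iota_Xp_X)$ in double leaves, with the identity as the top member. As above, the top coefficient is $1$. This gives an element
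\[ e_X\in\id_X+\II_n\qquad\text{with}\qquad\FF(e_X)=\FF(\iota_Xp_X),\]
which uses only colours in $M$. It is unique by \eqref{lowerinj}.

By uniqueness, $e_X^2=e_X=\bar e_X$. By Lemma \ref{wall}(1), $e_X\iota_X=\iota_X$, and flipping gives $p_Xe_X=p_X$. Therefore
\[ z_X=e_X-\iota_Xp_X \]
is an idempotent with $\FF(z_X)=0$. Let $N$ be its image in the additive Karoubi envelope. We must show that $N=0$.

Let $\rho\colon X\to X'$ be a rex move with reverse $\rho'$. Then $\rho e_X\rho'\in\id+\II_n$ by the third stage. Uniqueness and \eqref{absorb} give $\rho z_X\rho'=z_{X'}$, and likewise $\rho'z_{X'}\rho=z_X$. So $N$ is independent of $X$ up to isomorphism. Define an ideal of $R$ by
\[ \ann=\{f\in R:\id_N\ot f=0\}. \]

\begin{lem}\label{Nprops}
The object $N$ has the following properties.
\begin{enumerate}
\item $NB_M=0$.
\item For each $s\in M$ we have $NB_s\cong N\oplus N$. There are morphisms $i_s\colon N\to NB_s$ and $a_s\colon NB_s\to N$ with $a_s(\id_N\ot f\ot\id_s)\,i_s=\id_N\ot\pa_s(f)$ for all $f\in R$. In particular $\ann$ is stable under $\pa_s$, and hence under $W_M$.
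\item For $L\subset J\subsetneq M$, the morphism $\id_N\ot\bar j_{L,J}$ is a split epimorphism, and $\id_N\ot j_{L,J}$ is a split monomorphism.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Lemma \ref{wall}(1), $z_X\,y\,\iota_X=0$ for all $y$. Lemma \ref{wall}(2) then gives $z_X\ot\id_{B_M}=0$.

(2) Choose $X=X_0s$, and put $G=(\id\ot\varepsilon_s)e_X\in\EE_n(X,X_0)$. Only one subexpression of the reduced word $X$ has endpoint $w_Ms$. By the second stage, $G$ is therefore $r(\id\ot\varepsilon_s)$ plus a combination of double leaves with endpoints of length at most $n-2$. By Lemma \ref{bend}, $G^\uparrow\in r\id+\II_n$.

Both $\pi_X$ and $\iota_X$ have the form $(\cdots)\ot\id_{\cab{s,\mt}}$. So $\iota_Xp_X$ commutes with the right coaction of $B_s$, which means that $\iota_Xp_X=((\id\ot\varepsilon_s)\iota_Xp_X)^\uparrow$. It follows that $\FF(G^\uparrow)=\FF(\iota_Xp_X)$. Thus $r=1$ and $G^\uparrow=e_X$.

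Hence $z_X=F^\uparrow$ for some $F$. By the Frobenius relations, any such morphism commutes with the right action and coaction of $B_s$ on $X_0s$. So $\id\ot\delta_s$ and $\id\ot m_s$ restrict to the required $i_s$ and $a_s$. The claims follow from \eqref{force} and \eqref{neck}.

(3) Choose $X=AZ$, where $Z$ is a reduced word for $w_J$. Put $e'=\id_A\ot\iota^J_Zp^J_Z$. Since $\ell(w_J)<n$, we have $e'\in\id+\II_n$. Also $p_Xe'=p_X$, and so $e_Xe'=e_X$ by uniqueness. Thus $z_X=z_Xe'$, and $N$ is a summand of $AB_J$.

It now suffices to prove both claims with $\cab{J,\mt}$ in place of $N$. By \eqref{neck}, $\cab{J,\mt}\cab{\mt,L}$ is a direct sum of copies of $\cab{J,L}$. By the zigzag relation, the cap $\cab{J,L}\cab{L,J}\cab{J,L}\to\cab{J,L}$ on the last two factors is a split epimorphism. The other claim is the flip of this one.
\end{proof}

Tensor \eqref{bigon} on the left with $\id_N$. Its left side vanishes by (1). Part (3) allows us to cancel $j_{L,K}$ and $\bar j_{L,J}$, and then to cancel $B_L$ by means of $\varepsilon_L=\bar j_{\mt,L}$. Therefore
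\[ \nu_{st}\in\ann\qquad\text{for all }s\ne t\text{ in }M.\]
For $J=M\setminus s$, the polynomial $\mu^J_M$ is a multiple of $\nu_{st}$. So by (2) and \eqref{trace},
\begin{equation}\label{index}
[W_M:W_J]=\pa^J_M(\mu^J_M)\in\ann .
\end{equation}
We now show that $1\in\ann$.

\emph{$M$ is reducible.} If $s$ and $t$ lie in different components, then $\nu_{st}$ is a unit.

\emph{$M$ has type $A$.} If $s$ and $t$ are the end nodes, then $\nu_{st}$ is a unit multiple of the highest root. By $W_M$-stability, $\ann$ contains a simple root. The Demazure operator of a neighbouring node sends that root to a unit.

\emph{$M$ has any other irreducible type.} By \eqref{index}, $\ann$ contains the following integers, where $k$ is the rank.
\[\begin{array}{c|c|c|c|c|c|c|c}
B_k&D_k&E_6&E_7&E_8&F_4&H_3&H_4\\\hline
2^k&2^{k-1}&27&576&240&24&12,\ 20&120
\end{array}\]
By Lemma \ref{primes} they generate the unit ideal, unless $M$ has type $B$ and $2$ is not invertible.

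\emph{$M$ has type $B$ and $2$ is not invertible.} Here \eqref{Sq} is available, and we use the notation of \S\ref{ss.square}. Take $d\in R^L$ with $\pa_s(d)=1$, and put $\xi=d\ot1-1\ot d\in\BS(Y)$. Then $\lambda\xi=0$, so \eqref{Sq} gives $\theta\xi=\varphi\bar\varphi\,\xi$. Thus the action of $\theta\xi$ on $\cab{\mt,J}Y\cab{J,\mt}$ factors through $B_M$.

By \eqref{neck}, $B_JB_KB_J$ is a direct sum of copies of this 1-morphism, compatibly with the two actions of $R^L$. So $\theta\xi$, acting on the factor $B_K$, kills $NB_JB_KB_J$. By (3) we can cancel the first $B_J$ and then replace $B_K$ by $B_s$. Since $NB_s\cong N\oplus N$, we can cancel the second $B_J$ too. Hence $\theta\xi$ kills $NB_s$. Composing with $i_s$ and $a_s$ gives
\[ \pa_s(\theta d)-\pa_s(\theta)\,d=\theta\in\ann .\]
Up to a unit, $\theta$ is conjugate to $\alpha_s$, and $\pa_t(\alpha_s)$ is a unit. So $1\in\ann$.

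In every case $N=0$. Hence $\iota_Xp_X=e_X$, which proves $(\mathrm B_n)$.

\subsection{Fifth stage: rex moves}

We prove \eqref{rexunique}. Let $w$ have length $n$ and right descent set $K$. Then $K$ is finitary, and $w=yw_K$ with lengths adding. Any two rex moves $\tau,\tau'\colon Z'\to Z$ between reduced words for $w_K$ agree modulo $\II_{\ell(w_K)}$. Indeed, by $(\mathrm B_{\ell(w_K)})$ and \eqref{absorb},
\[ \tau\equiv\tau\,\iota_{Z'}p_{Z'}=\iota_Zp_{Z'}=\tau'\iota_{Z'}p_{Z'}\equiv\tau'.\]

Fix reduced words $X_y$ for $y$ and $Z$ for $w_K$. Let $X$ be a reduced word for $w$ that ends in $s$. Choose a reduced word $Z'$ for $w_K$ that ends in $s$, a rex move $\rho\ot\id_s\colon X\to X_yZ'$, and a rex move $\tau\colon Z'\to Z$. Put $\gamma_X=(\id\ot\tau)(\rho\ot\id_s)$. Any two choices of $Z'$ are joined by a rex move that fixes the last letter. So, by (I2) and the previous paragraph, the class of $\gamma_X$ modulo $\II_n$ depends only on $X$.

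We claim that $\gamma_{X'}b\equiv\gamma_X$ for every braid layer $b\colon X\to X'$. If $b$ fixes the last letter, then $\gamma_{X'}b$ is itself a valid choice of $\gamma_X$. Otherwise $b=\id_A\ot\beta$, with colours $s,t\in K$. Then $A$ is a reduced word for $y\,(w_Kw_{\{s,t\}})$, so there is a rex move $A\to X_yA'$. Using it to define both $\gamma_X$ and $\gamma_{X'}$ proves the claim.

Every rex move $X\to X'$ is therefore congruent to $\gamma_{X'}^{-1}\gamma_X$ modulo $\II_n$. This completes the proof of Proposition \ref{main}. \qed

\subsection{Reduction to words}\label{ss.reduce}

\begin{lem}\label{allE}
Every 2-morphism of $\DD$ between words lies in $\EE$.
\end{lem}

\begin{proof}
Let $\mathcal T$ be the linear monoidal subcategory generated by polynomials, the structure maps of the $B_K$, and the maps $j_{I,K}$ and $\bar j_{I,K}$. Consider $Y=\cab{I_0,I_1}\cdots\cab{I_{d-1},I_d}$ with $d\ge1$, where consecutive sets are nested and possibly equal. Put $Y^\sharp=B_{I_0\cup I_1}\cdots B_{I_{d-1}\cup I_d}$. Inserting cups $\cab{I_k,\mt}\cab{\mt,I_k}$ for $0<k<d$ gives a morphism
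\[i_Y\colon\cab{\mt,I_0}Y\cab{I_d,\mt}\to Y^\sharp.\]
Caps decorated with the $P_{I_k}$ give a left inverse $r_Y$. For $g\colon Y\to Y'$, put $g^\sharp=i_{Y'}(\id\ot g\ot\id)r_Y$.

We claim that $g^\sharp\in\mathcal T$. This is clear for polynomials. For the transitivity map $\cab{I,J}\cab{J,K}\to\cab{I,K}$ with $I\subset J\subset K$, for the counterclockwise cap, and for the clockwise cap, $g^\sharp$ is respectively
\[ m_K(j_{J,K}\ot P_J\ot\id),\qquad m_K(\id\ot P_I\ot\id),\qquad \bar j_{I,K}\,m_K(\id\ot P_K\ot\id).\]
The generators in the opposite direction give the flips of these, with the polynomial omitted. Descending chains are symmetric.

The operation $\sharp$ respects vertical composition. If $g$ and $h$ meet in a region $I$, then $(g\ot h)^\sharp=(g^\sharp\ot h^\sharp)\circ o$, where $o$ acts on the two adjacent factors $B_KB_{K'}$. It consists of multiplication by $P_I$ between them, then the left coaction of $B_I$ on $B_{K'}$, then the right action of $B_I$ on $B_K$. So $o\in\mathcal T$, and the claim follows. If $Y$ and $Y'$ are words, then $i_Y$ and $r_{Y'}$ lie in $\mathcal T$. Hence so does $g=r_{Y'}g^\sharp i_Y$.

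Now write $g$ in terms of the generators of $\mathcal T$, and insert $\id_{B_K}=p_X\iota_X$ on every intermediate factor. This expresses $g$ in terms of polynomials and morphisms $\iota^K_{Z'}\pi^K_Z$ for various words $Z,Z'$. Append a reduced word for $w_K$ to $Z$ by means of units, and apply \eqref{demprod}. This gives $\pi_Z\in p_X\circ\EE$, and dually $\iota_{Z'}\in\EE\circ\iota_X$. Finally, $\iota_Xp_X\in\EE$ by Proposition \ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
The functor $\FF$ descends to $\DD$ by Lemmas \ref{JWexists} and \ref{squareholds}. By Proposition \ref{main} and Lemma \ref{allE}, it is injective on 2-morphisms between words. Suppose that $\FF(g)=0$ for some $g\colon Y\to Y'$. The 1-morphisms $Y^\sharp$ and $Y'^\sharp$ are retracts of words, so $g^\sharp=0$. Hence $\id_{\cab{\mt,I}}\ot g\ot\id_{\cab{J,\mt}}=0$. The identities of $I$ and $J$ are retracts of $\cab{I,\mt}\cab{\mt,I}$ and $\cab{J,\mt}\cab{\mt,J}$, so $g=0$. The statement about double leaves now follows from Theorem \ref{thmA}.
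\end{proof}

\subsection{The square relation is needed}

\begin{proof}[Proof of Theorem \ref{thmC}]
When $2$ is invertible, we proved injectivity without imposing \eqref{Sq}. The first claim therefore follows from Lemma \ref{squareholds}.

Let $S$ have type $B_n$ with $n\ge3$, and let $\mathbb F=\Bbbk/\mathfrak m$ be a field of characteristic $2$. Let $\mathfrak n\subset R^S$ be the ideal generated by $\mathfrak m$ and the invariants of positive degree. Lemma \ref{primes}, applied to $g=w_S=-1$, shows that some root vanishes in $\Lambda$. Then its whole orbit vanishes. Each orbit contains a positive root of full support, so there is such a root $\gamma$ with $\alpha_s^\vee(\gamma)\in\mathfrak m$ for all $s$.

The elements $\pa_w(P_S)$ form a basis of $R$ over $R^S$. By \eqref{trace},
\[\pa_S(\gamma\,\pa_w(P_S))\doteq\pa_S(\pa_{w^{-1}}(\gamma)P_S)\in\mathfrak n\qquad\text{for all }w.\]
Expanding $\gamma$ in the dual basis gives $\gamma\in\mathfrak nR$. Since $R^I$ is a direct summand of $R$, every multiple of $\gamma$ that lies in $R^I$ belongs to $\mathfrak nR^I$.

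Define $\FF'$ on a diagram to be zero if some region is labelled $S$, and to be the reduction of $\FF$ modulo $\mathfrak n$ otherwise. In each relation of $\Frob$, the label $S$ occurs in all terms or in none, with three exceptions. These are the clockwise circle, the first hard Reidemeister II relation, and the hard Reidemeister III relation. In each of them, the side without $S$ carries a product of roots that includes all positive roots of full support. That side vanishes modulo $\mathfrak n$. So $\FF'$ is well defined on $\Frob$. It respects \eqref{JW}, since $n\ge3$.

Let $X$ be a reduced word for $w_S$. By Proposition \ref{regular}, there is a combination $e$ of ordinary double leaves with $\FF(e)=\FF(\iota_Xp_X)$. It has no region labelled $S$, so $\FF'(e)$ preserves $\one$ and is nonzero. But $\FF'(\iota_Xp_X)=0$. Hence $\FF$ is not injective on the quotient of $\Frob$ by \eqref{JW} alone. By Theorem \ref{thmB}, the relations \eqref{Sq} do not all hold in that quotient.
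\end{proof}

\end{document}
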